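# Prescribing the Dirac spectrum and the number of harmonic spinors

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed connected spin manifold of dimension at least three, any finite part of the Dirac spectrum can be prescribed, with arbitrary multiplicities and including the kernel. The only constraints are the symmetries of the spinor bundle and the index theorem. This proves a conjecture of Dahl. In particular, every such manifold has metrics with arbitrarily many harmonic spinors. These metrics are dense in the Hölder topology $C^{0,1/2}$, and the exponent $1/2$ is sharp.

## 1. Introduction

Friedrich's inequality [Fr] bounds Dirac eigenvalues from below by the scalar curvature. Kirchberg [K] obtained lower bounds and vanishing theorems from the Ricci and Weyl tensors, without assuming positive scalar curvature. Behind such results lies a basic question: which restrictions on the small eigenvalues come from the geometry, and which from the manifold itself? We determine all restrictions of the second kind.

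Throughout, $M$ is a closed connected spin manifold of dimension $n\ge3$ with a fixed spin structure, and all metrics are smooth. Let $m_g(\lambda)$ be the complex multiplicity of $\lambda$ as an eigenvalue of the classical Dirac operator of $g$. Thus $m_g(0)$ is the dimension of the space of harmonic spinors. The index theorem gives $m_g(0)\ge a(M)$, where

$$a(M)=\begin{cases}|\hat A(M)|& n\equiv0 \bmod 4,\\ 1& n\equiv1\bmod 8,\ \alpha(M)\neq0,\\ 2& n\equiv2\bmod 8,\ \alpha(M)\ne0,\\ 0&\text{otherwise.}\end{cases}$$

Define $d_n$ as follows.

| $n \bmod 8$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $d_n$ | 2 | 2 | 4 | 2 | 4 | 2 | 2 | 1 |

Let $L>0$. A finitely supported function $m:[-L,L]\to\mathbb N_0$ is *admissible* if

1. $m(\lambda)=m(-\lambda)$ when $n\not\equiv3\bmod4$;
2. all values of $m$ are even when $n\equiv2,3,4\bmod8$;
3. $m(0)\in a(M)+d_n\mathbb N_0$.

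These conditions are classical necessary conditions on $m_g$.

**Theorem A.** *There is a metric $g$ on $M$ with $m_g=m$ on $[-L,L]$ if and only if $m$ is admissible. In particular, the dimensions of spaces of harmonic spinors on $M$ are exactly the numbers $a(M)+kd_n$, $k\ge0$.*

Up to scale, the metric can be a small local perturbation of any given one.

**Theorem B.** *Let $m$ be admissible, $g_0$ a metric on $M$, $U\subset M$ a nonempty open set, and $\varepsilon>0$. There are a metric $g$ and a constant $c>0$ such that $m_{c^2g}=m$ on $[-L,L]$ and*
$$g=g_0\text{ outside }U,\qquad dv_g=dv_{g_0},\qquad \|g-g_0\|_{C^{0,1/2}}<\varepsilon .$$
*In particular, $m_g(0)=m(0)$.*

**Theorem C.** *Let $\frac12<\beta<1$. Every metric $g_0$ has a $C^{0,\beta}$-neighbourhood on which $m_g(0)\le m_{g_0}(0)$.*

For example, the round metric on $S^n$ is a $C^{0,\beta}$-limit of metrics with harmonic spinors exactly when $\beta\le\frac12$. Theorem B also limits every possible vanishing theorem of the kind in [K]. Its hypothesis must constrain the metric on every open set, and cannot be open in $C^{0,1/2}$.

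### Previous results

*Prescribing eigenvalues.* For the Laplacian, the analogue of Theorem A is due to Colin de Verdière [CdV]. Dahl [D1] prescribed finitely many simple nonzero Dirac eigenvalues and conjectured Theorem A. Nowaczyk [No] proved that for $n\equiv0,6,7\bmod 8$ some metric has at least one multiple eigenvalue.

*Existence of harmonic spinors.* Bär and Dahl [BD, Conjecture A] conjectured that every $M$ has a metric with $m_g(0)>0$, and suggested that $m_g(0)$ is unbounded. Existence was proved by Hitchin [H] for $n\equiv0,1,7\bmod8$, by Bär [B] for $n\equiv3\bmod4$, and by Crowley, Schick and Steimle [CSS] for $n\ge6$. Dahl [D2] treated spheres of dimension at least five. The preprint [Fa] asserts existence for $n\geq4$, while Lockman [L] lists $n=4,5$ as open in June 2026. Unboundedness was known on special manifolds, such as $S^{4k+3}$ [H, B] and $S^{4k}$ [S].

*Minimal kernels.* Ammann, Dahl and Humbert [ADH1, ADH2] proved that the value $a(M)$ is attained, even by a local change of any metric.

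Theorem A settles Dahl's conjecture and the Bär–Dahl conjecture, including unboundedness, in all dimensions $n\ge3$. To my knowledge Theorems B and C are also new. Continuity of the spectrum in the $C^1$ topology is classical [B].

### Method

A disjoint union of flat tori has many harmonic spinors, but perturbations destroy them. We attach long handles whose lengths control every matrix entry of the Dirac operator on this kernel. The large kernel then becomes a transverse zero, in the sense of the Arnold hypothesis used in [CdV]. We show that transverse zeros survive surgeries of codimension at least two, using the neck geometry of [ADH1]. This moves the kernel to $M$ and gives Theorem A.

For Theorem B, we first replace a large change of metric by a 3-form potential, using Nash's decomposition of metrics [Na]. The mechanism resembles the slowing of Dirac particles by periodic potentials [P]. We then produce the potential by small oscillations of the metric. The quadratic term responsible for this appears, on the 3-torus, in [DLV].

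## 2. Preliminaries

### 2.1. The Clifford-linear operator

To treat all dimensions at once, we use the real bundle $\mathfrak S=P_{\rm Spin}\times_{{\rm Spin}(n)}Cl_n$, with the convention $e^2=-|e|^2$; see [LM, II.7]. It is $\mathbb Z/2$-graded and has a parallel right $Cl_n$-action. Its Dirac operator $D_g$ is self-adjoint, odd and $Cl_n$-linear. The classical Dirac operator is $D_g\otimes1$ on $\mathfrak S\otimes_{Cl_n}\Sigma_n$, where $\Sigma_n$ is the complex spinor module.

A *module* will mean a finite-dimensional graded right $Cl_n$-module $K$ with an inner product for which the grading involution $\epsilon$ and unit vectors act isometrically. Isomorphic modules are isometric, by polar decomposition.

Let $\mathcal S(K)$ be the space of odd, self-adjoint, $Cl_n$-linear endomorphisms of $K$. We identify it with the space of quadratic forms $F$ on $K$ such that $F(\epsilon v)=-F(v)$ and $F(ve)=F(v)$ for unit vectors $e$.

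**Lemma 2.1.** *Each $m_g|_{[-L,L]}$ is admissible. Conversely, let $m$ be admissible. If $K=\ker D_g$ for a metric $g$ on $M$, and $\dim K$ exceeds a bound depending only on $M$ and $m$, then there is $A_0\in\mathcal S(K)$ such that $A_0\otimes1$ on $K\otimes_{Cl_n}\Sigma_n$ has multiplicity function $m$ on $[-L,L]$.*

*Proof.* Let $P$ be the irreducible ungraded right $Cl_n$-module with $P\otimes_{Cl_n}\Sigma_n\ne0$. By the classification of Clifford algebras, this tensor product has complex dimension $\kappa=2$ if $n\equiv2,3,4\bmod8$, and $\kappa=1$ otherwise. Define a graded module $\hat P=P\oplus P$ and $\sigma\in\mathcal S(\hat P)$ by
$$(x,y)e=(ye,xe),\qquad \sigma(x,y)=(y,x).$$
The $+1$-eigenspace of $\sigma$ is $P$. The $-1$-eigenspace is $P$ with the action of vectors negated. It is isomorphic to $P$ unless $n\equiv3\bmod4$, in which case its tensor product with $\Sigma_n$ vanishes.

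Hence, for $\lambda\neq0$, the block $(\hat P,\lambda\sigma)$ contributes the eigenvalue $\lambda$ with multiplicity $\kappa$. If $n\not\equiv3\bmod4$, it also contributes $-\lambda$ with multiplicity $\kappa$. The total is $d_n$.

The nonzero eigenspaces of $D_g$ split into such blocks. The classification of graded modules and the Clifford index theorem [LM, I.5, II.7, III.16] give
$$\ker D_g\cong K_M\oplus\hat P^{\,r},\qquad \dim_{\mathbb C}K_M\otimes_{Cl_n}\Sigma_n=a(M),$$
for some $r\ge0$. This proves admissibility. For the converse, take $A_0=0$ on $K_M$, realize the rest of $m$ by blocks $\lambda\sigma$ (allowing $\lambda=0$), and use $(L+1)\sigma$ on the remaining copies of $\hat P$. ∎

### 2.2. Changing the metric

Let $G$ be a metric, with connection $\nabla$ and local orthonormal frame $(e_i)$. Let $b$ be an automorphism of the tangent bundle which is either positive symmetric or close to the identity. Let $G_b$ be the metric for which $(be_i)$ is orthonormal. The spin lift of $b$, multiplied by $(dv_G/dv_{G_b})^{1/2}$, identifies the two $L^2$-spaces of spinors unitarily. It preserves the grading and the right action.

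**Lemma 2.2.** *Under this identification,*
$$D_{G_b}=\sum_i e_i\cdot\nabla_{be_i}+\tfrac12\operatorname{div}b+\Theta(b),\tag{1}$$
*where the following vector and 3-form act by Clifford multiplication:*
$$\operatorname{div}b=\sum_{i,k}\langle(\nabla_{e_k}b)e_i,e_k\rangle e_i,\qquad
\Theta(b)=\frac14\sum_{i,k,l\ \rm distinct}\langle b^{-1}(\nabla_{be_i}b)e_k,e_l\rangle\, e_ie_ke_l .$$

*Proof.* Pull back the Levi-Civita connection of $G_b$ by $b$ and write it as $\nabla+\Gamma$. Put $\Gamma_{ikl}=\langle\Gamma_{be_i}e_k,e_l\rangle$. Before the volume correction, the operator is
$$\sum e_i\cdot\nabla_{be_i}+\tfrac14\sum\Gamma_{ikl}e_ie_ke_l.$$
Both Levi-Civita connections are torsion free, so
$$\Gamma_{ikl}-\Gamma_{kil}=\big\langle b^{-1}\big((\nabla_{be_i}b)e_k-(\nabla_{be_k}b)e_i\big),e_l\big\rangle.$$
Thus the terms with distinct indices sum to $\Theta(b)$, which is symmetric. The remaining terms and the volume correction are multiplication by a vector, which is skew. The formal adjoint of $\sum e_i\cdot\nabla_{be_i}$ is $\sum e_i\cdot\nabla_{be_i}+\operatorname{div}b$. Since the whole operator is symmetric, that vector is $\frac12\operatorname{div}b$. ∎

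Unless stated otherwise, we compare metrics using the positive symmetric $b$. For such $b$ the linearization of $\Theta$ at $b=1$ vanishes. So a variation $\dot G=h$ gives the Bourguignon–Gauduchon formula [BG]
$$Q_h(\psi):=\langle\dot D\psi,\psi\rangle_{L^2}=-\frac12\int\sum_{i,k}h_{ik}\langle e_i\cdot\nabla_{e_k}\psi,\psi\rangle\,dv_G .\tag{2}$$
Its restriction to $K=\ker D_G$ lies in $\mathcal S(K)$. Other unitary identifications change $\dot D$ by a commutator with $D$, so they give the same form on $K$.

We also use conformal covariance: with $\mu=(n-1)/2$, and without the volume correction,
$$D_{w^2G}(w^{-\mu}\psi)=w^{-\mu-1}D_G\psi .\tag{3}$$

### 2.3. Regular metrics

Fix $g_0$ and $U$. After shrinking $U$, we may assume that it is the interior of a closed coordinate ball. Put $M_0=M\setminus U$.

A *modification* is a closed Riemannian spin manifold $(X,g)$, possibly disconnected, that contains as an open subset a neighbourhood of $M_0$ in $(M,g_0)$, with its spin structure. It is *regular* if
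$$h\longmapsto Q_h\in\mathcal S(\ker D_g)$$
is surjective on symmetric tensors with compact support in $X\setminus M_0$.

Sections 3–5 prove the following.

**Proposition 2.3.** *There are regular metrics on $M$, equal to $g_0$ near $M_0$, whose kernels have arbitrarily large dimension.*

## 3. Reduction to finite dimensions

Let $(X,g)$ be a closed Riemannian spin manifold and $K=\ker D_g$. Let $S\subset X$ be a closed submanifold of codimension at least two, and let $r$ be the distance to $S$. Choose a small open neighbourhood $N$ of $S$ and a smooth function $\chi\ge0$, supported outside $N$, such that $\int\chi|v|^2>0$ for all nonzero $v\in K$.

On $X\setminus S$ put $\hat g=w^2g$, where $w>0$ equals $1/r$ near $S$ and $1$ outside $N$.

Consider a closed Riemannian spin manifold containing $(X\setminus N,g)$. Let $D'$ be its Dirac operator, possibly after a change of metric supported in $X\setminus N$ and the identification of §2.2. Given $v\in K$, we seek a spinor $\psi$ and $u\in K$ with
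$$D'\psi=\chi u,\qquad \int\chi\langle\psi-v,v'\rangle=0\quad\text{for all }v'\in K.\tag{4}$$
This is a Fredholm problem of index zero. If the homogeneous problem has only the zero solution, we call (4) *well posed*. It then has a unique solution $(\psi_v,u_v)$, which depends smoothly on parameters. Define
$$E(v)=\langle D'\psi_v,\psi_v\rangle_{L^2}.$$
By uniqueness, $v\mapsto\psi_v$ is even and $Cl_n$-linear, so $E\in\mathcal S(K)$. The bilinear form of $E$ is $\int\chi\langle u_v,v'\rangle$. Every element of $\ker D'$ solves (4) with $u=0$ and some $v$. Therefore
$$E=0\quad\Longrightarrow\quad v\mapsto\psi_v\text{ is a module isomorphism }K\to\ker D'.\tag{5}$$
When $D'$ varies, the constraint in (4) gives $\langle D'\psi_v,\dot\psi_v\rangle=\int\chi\langle u_v,\dot\psi_v\rangle=0$. Hence
$$\dot E(v)=\langle\dot D'\psi_v,\psi_v\rangle_{L^2}.\tag{6}$$
Consequently, in a family of modifications, **a zero of $E$ at which $dE$ is surjective is a regular metric with kernel isomorphic to $K$.**

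**Lemma 3.1.** *Let $(Y_j,g_j)$ be closed Riemannian spin manifolds containing $(\{r\ge r_j\},\hat g)$, where $r_j\to0$. Suppose that for a fixed set $Z=\{r\ge\rho\}\supset X\setminus N$,*
$$\|D_{g_j}\varphi\|_{L^2}\ge\tfrac14\|\varphi\|_{L^2}\quad\text{whenever }\operatorname{supp}\varphi\subset Y_j\setminus Z.\tag{7}$$
*Let $h_j\to0$ in $C^\infty$, with support in $X\setminus N$. Then (4) is well posed for $D_j=D_{g_j+h_j}$ and large $j$. Moreover, $E_j\to0$ and $\psi^j_v\to w^{-\mu}v$ in $C^\infty_{\rm loc}(X\setminus S)$.*

*Proof.* Put $Z'=\{r\ge\rho/2\}$. Suppose that
$$D_j\psi_j=\chi u_j,\qquad \|\psi_j\|_{L^2(Z')}+|u_j|=1.$$
Apply (7) to $\zeta\psi_j$, where $\zeta$ is a fixed cutoff equal to $0$ near $Z$ and to $1$ outside $Z'$. This bounds $\psi_j$ in $L^2(Y_j)$. By elliptic estimates, along a subsequence $u_j\to u$ and $\psi_j\to w^{-\mu}\psi$ in $C^\infty_{\rm loc}(X\setminus S)$, with $(\psi,u)\ne0$. By (3) and the $L^2$ bound,
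$$D_g\psi=\chi u\ \text{ on }X\setminus S,\qquad \int w|\psi|^2dv_g<\infty .$$

The equation holds weakly across $S$. Indeed, cutting off a test spinor at distance $\delta$ from $S$ gives an error at most
$$C\delta^{-1}\operatorname{vol}\{r<2\delta\}^{1/2}\,\|\psi\|_{L^2(\{r<2\delta\})},$$
which tends to zero because $S$ has codimension at least two. Pairing the equation with $u\in K$ gives $\int\chi|u|^2=0$. Thus $u=0$ and $\psi$ is a nonzero element of $K$.

In particular, the functionals $\int\chi\langle\psi_j,\cdot\rangle$ on $K$ cannot tend to zero. This excludes nonzero solutions of the homogeneous problem for large $j$. By normalization, it also shows that $\|\psi_v^j\|_{L^2(Z')}+|u^j_v|$ is bounded for each $v$. The same compactness argument now applies to $(\psi_v^j,u_v^j)$. Every limit has $u=0$ and $\psi\in K$, and the constraint in (4) forces $\psi=v$. ∎

## 4. Handles make any kernel regular

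**Proposition 4.1.** *Let $(X,g)$ be a modification each of whose components contains a Euclidean ball disjoint from $M_0$. Then finitely many $0$-dimensional spin surgeries in these balls produce a regular modification with kernel isomorphic to $K=\ker D_g$.*

*Proof.* Let $\Omega$ be the union of these open balls. Oriented Euclidean coordinates trivialize $\mathfrak S$ over $\Omega$, so spinors there are $Cl_n$-valued functions.

*Step 1: a spanning set.* For $p,q\in\Omega$ and an odd element $\gamma\in{\rm Pin}(n)$, put
$$F_{p,q,\gamma}(v)=\langle\gamma v(p),v(q)\rangle,\qquad v\in K.$$
These forms belong to $\mathcal S(K)$. We claim that they span it.

Let ${\rm ev}_p:K\to Cl_n$ be evaluation at $p$. If $B\in\mathcal S(K)$ is orthogonal to all these forms for the trace inner product, then
$$\operatorname{tr}(\gamma\circ{\rm ev}_pB\,{\rm ev}_q^*)=0\quad\text{for all }p,q,\gamma.$$
The endomorphism ${\rm ev}_pB\,{\rm ev}_q^*$ of $Cl_n$ is odd and commutes with right multiplication. So it and its adjoint are left multiplications by odd elements. The elements $\gamma$ span the odd part of $Cl_n$, and hence ${\rm ev}_pB\,{\rm ev}_q^*=0$.

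By unique continuation, a harmonic spinor vanishing on $\Omega$ is zero. Thus the maps ${\rm ev}_p$ have no common kernel, and the images of the maps ${\rm ev}_q^*$ span $K$. So $B=0$, proving the claim.

Choose a basis among these forms and add their negatives, obtained by replacing $\gamma$ with $-\gamma$. Call the resulting forms $F_i=F_{p_i,q_i,\gamma_i}$. The map
$$s\longmapsto\sum_i s_iF_i\tag{8}$$
is onto and vanishes at $(1,\dots,1)$. Move the points slightly so that they are all distinct. Then (8) is still onto, and it vanishes at some $s^*$ with positive entries.

*Step 2: the handles.* Apply §3 with $S=\{p_i,q_i\}$ and $w=1/r$ for $r\le r_0$, where $r_0$ is small. In the coordinates $x=r_0e^{-z}\theta$ centred at a point of $S$, the metric $\hat g$ is the round cylinder $[0,\infty)\times S^{n-1}$.

Let $\rho_i\in O(n)$ be the orientation-reversing map covered by $\gamma_i$. For $\ell_i>0$, keep the parts $0\le z\le\ell_i$ of the cylinders at $p_i$ and $q_i$, and identify them by
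$$(z,\theta)\sim(\ell_i-z,\rho_i\theta).$$
In Euclidean coordinates this is an inversion followed by $\rho_i$. The orthogonal part of its differential is $\rho_i$ composed with the reflection in $\theta^\perp$, which lifts to $\gamma_i\theta\in{\rm Spin}(n)$. We glue the spin structures with this lift. Spinors then satisfy
$$\psi_{q_i}(\ell_i-z,\rho_i\theta)=\gamma_i\theta\,\psi_{p_i}(z,\theta).\tag{9}$$
This defines a modification $Y_\ell$, obtained from $X$ by $0$-dimensional spin surgeries.

On a cylinder,
$$D=\nu(\partial_z+T),$$
where $\nu$ is left multiplication by $-\theta$. The operator $T$ on $S^{n-1}$ is self-adjoint and anticommutes with $\nu$. It is a sum of copies of the Dirac operator of the round sphere, so its eigenvalues are $\pm(\mu+k)$, $k\ge0$. By (3), eigensections for $\mu+k$ correspond to Euclidean harmonic spinors that are homogeneous polynomials of degree $k$. In particular, the $\mu$-eigenspace consists of the constants.

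Since $D^2=-\partial_z^2+T^2$, condition (7) holds. By Lemma 3.1, $E(\ell)$ is defined when all $\ell_i$ are large, and $E(\ell)\to0$ as $\min_i\ell_i\to\infty$.

*Step 3: differentiating in the lengths.* Fix a handle and drop its index. On it $\psi_v$ is harmonic, so
$$\psi_v(z)=e^{-zT}\xi+\nu e^{-(\ell-z)T}\eta .$$
Here $\xi$ and $\eta$ are the projections of $\psi_v(0)$ and $\nu^{-1}\psi_v(\ell)$ to the positive spectral subspace of $T$. By (9),
$$\nu^{-1}\psi_p(\ell,\theta)=\gamma^{-1}\psi_q(0,\rho\theta).$$
Lemma 3.1 shows that $\xi,\eta$ stay bounded as all lengths tend to infinity. By the mean value property, their constant parts tend to $r_0^\mu v(p)$ and $r_0^\mu\gamma^{-1}v(q)$.

Increasing $\ell$ corresponds to the variation $h=2f(z)\,dz^2$, where $f$ is supported in the handle and $\int f\,dz=1$. By (2) and (6),
$$\partial_\ell E(v)=\int f(z)\,\langle\nu T\psi_v,\psi_v\rangle_{L^2(S^{n-1})}\,dz
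=2\langle Te^{-\ell T}\xi,\eta\rangle_{L^2(S^{n-1})}.$$
The nonconstant modes contribute $O(e^{-(\mu+1)\ell})$. Restoring indices, we obtain
$$\partial_{\ell_i}E=\mu C_0e^{-\mu\ell_i}\big(F_i+o(1)\big),\qquad C_0=2r_0^{2\mu}\operatorname{vol}(S^{n-1}),$$
as $\min_k\ell_k\to\infty$.

*Step 4: a transverse zero.* Use the variables $s_i=e^{-\mu\ell_i}$. As $s\to0$ in the open positive orthant, $E\to0$ and $\partial E/\partial s_i\to-C_0F_i$. Integration along rays gives
$$\delta^{-1}E(\delta s)\longrightarrow-C_0\sum_i s_iF_i\qquad(\delta\to0)$$
in $C^1$ near $s^*$. The limit is a surjective linear map vanishing at $s^*$. So for small $\delta$, the map $E$ has a zero at which $dE$ is surjective. By (5) and (6), this is the required metric. ∎

## 5. Regular kernels survive surgery

**Proposition 5.1.** *Let $(X,g)$ be a regular modification. Let $Y$ be obtained by spin surgery on a sphere $S\subset X\setminus M_0$ of dimension $k\le n-2$. Then $Y$ has a metric making it a regular modification with kernel isomorphic to $K=\ker D_g$.*

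*Proof.* By (2), the form $Q_h$ on $K$ depends continuously on $h\in L^1$. So we can cut off variations near $S$ without losing surjectivity. Choose a linear family $h_t$, $t\in\mathcal S(K)$, supported in a compact subset of $X\setminus(S\cup M_0)$, with $Q_{h_t}=t$. Choose $N$ in §3 with closure disjoint from this set and from $M_0$.

*The metrics.* Put $l=n-k-1\ge1$. Use the normal exponential map and an orthonormal framing representing the surgery. Near $S$, the metric $g$ differs from $g_S+dr^2+r^2g_{S^l}$ by a smooth tensor vanishing on $S$. Put
$$g'=r^{-2}(g_S+dr^2)+g_{S^l}.$$
Then $\hat g-g'$ and its first covariant derivative are $O(r)$, measured with $g'$. The scalar curvature of $g'$ is $r^2\operatorname{scal}_S-k(k+1)+l(l-1)$, which is bounded.

Let $r_j\to0$. Using a fixed cutoff function of $r/r_j$, interpolate from $\hat g$ on $\{r\ge3r_j\}$ to $g'$ on $\{r\le2r_j\}$. Cut at $r=r_j$ and glue in $D^{k+1}\times S^l$. Give it the product of $g_{S^l}$ with any metric on the disc that extends $r^{-2}(g_S+dr^2)$ smoothly. This defines $g_j$ on $Y$.

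*Verification of (7).* The region $Y\setminus\{r\ge\rho\}$ is the product of an open disc with $S^l$. It carries a product metric $g_j'$, equal to $g'$ for $r\ge r_j$ and to $g_j$ on the inserted piece. The sphere $S^l$ has the bounding spin structure, because it bounds a normal disc in $X$. The product formula for $D^2$ therefore gives
$$\|D_{g_j'}\varphi\|\ge\tfrac l2\|\varphi\|\ge\tfrac12\|\varphi\|$$
for $\varphi$ supported in this region.

The difference $g_j-g_j'$ is $O(\rho)$ in $C^1$ and is supported in $\{r\ge2r_j\}$. Let $\zeta$ be a fixed cutoff function of $r/r_j$ that vanishes on the inserted piece and equals $1$ for $r\ge2r_j$. Its gradient is uniformly bounded. The Lichnerowicz formula for $\zeta\varphi$ gives
$$\|\nabla\varphi\|_{L^2(\{r\ge2r_j\})}\le C(\|D_{g_j'}\varphi\|+\|\varphi\|).$$
By (1),
$$\|(D_{g_j}-D_{g_j'})\varphi\|\le C\rho\,(\|D_{g_j'}\varphi\|+\|\varphi\|),$$
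with $C$ independent of $j$ and of small $\rho$. Thus (7) holds for a fixed small $\rho$.

*The zero.* Let $E_j(t)$ be the form of §3 for $g_j+h_t$. Apply Lemma 3.1 along arbitrary sequences $(j,t)\to(\infty,0)$. It shows that $E_j(t)$ is defined for large $j$ and small $t$, and that $E_j(0)\to0$. By (6), it also gives $dE_j(t)\to{\rm id}$.

Hence there is $\delta>0$ such that, for large $j$,
$$\|dE_j(t)-{\rm id}\|\le\tfrac12\quad(|t|\le\delta),\qquad |E_j(0)|<\delta/2 .$$
The map $t\mapsto t-E_j(t)$ is a contraction of this ball. Its fixed point is a zero of $E_j$ at which $dE_j$ is invertible. ∎

We need a standard bordism fact; compare [ADH1].

**Lemma 5.2.** *A nonempty closed spin null-bordant $n$-manifold, $n\ge3$, can be turned into $S^n$ by spin surgeries of dimension at most $n-2$.*

*Proof.* Choose a connected spin bordism to $S^n$, and a handle decomposition ordered by index, without handles of index $0$ or $n+1$. The handles of index at most $n-1$ are surgeries of the permitted dimensions. The remaining handles, read backwards, are $1$-handles on $S^n$. So we have reached a connected sum of copies of $S^1\times S^{n-1}$.

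Surgery on the circles $S^1\times\{\rm pt\}$ gives $S^n$. To make it a spin surgery, twist the framing if necessary by a loop generating $\pi_1SO(n-1)$. This twist extends to a diffeomorphism of $S^1\times S^{n-1}$, so the result is still $S^n$. ∎

**Proof of Proposition 2.3.** Change $g_0$ on a compact subset of $U$ so that it is Euclidean on a small ball. Let $X$ be the disjoint union of this manifold with $k$ flat tori $T^n$, each with the translation-invariant spin structure. Its kernel has dimension at least $2^nk$. Proposition 4.1 gives a regular modification $Y$ with the same kernel.

Temporarily replace $M_0\subset Y$ by the ball $B_0=S^n\setminus U$, regarding $U$ as a ball in $\mathbb R^n\subset S^n$. The result is spin bordant to $S^n\sqcup kT^n$. It is null-bordant, since $T^n=T^3\times T^{n-3}$ and $\Omega_3^{\rm Spin}=0$. By Lemma 5.2 it can be turned into $S^n$ by permitted surgeries. Each surgery sphere can be isotoped off $B_0$. By the disc theorem, we may assume that the final embedding of a neighbourhood of $B_0$ in $S^n$ is standard.

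Now put $M_0$ back. The same surgeries turn $Y$ into $M$, with the identity identification near $M_0$. The spin structure is the original one, since it extends uniquely over $U$. Apply Proposition 5.1 to each surgery. ∎

## 6. Proof of Theorem A

Fix an admissible $m$. Choose a regular metric $g_1$ from Proposition 2.3 whose kernel $K$ is large enough for Lemma 2.1, and let $A_0\in\mathcal S(K)$ be given by that lemma. Choose a linear family $h_t$, compactly supported in $U$, with $Q_{h_t}=t$. Write
$$g(t)=g_1+h_t$$
for $t$ in a small closed ball $\Delta\subset\mathcal S(K)$ about $0$.

A *family* $(G,H)$ consists of metrics $G_t$ and 3-forms $H_t$ on $M$, smooth in $t\in\Delta$, with $G_t=g_0$ and $H_t=0$ outside a compact subset of $U$. The operators $\mathcal D_t=D_{G_t}+H_t$ are self-adjoint, odd and $Cl_n$-linear. We regard them as acting on one Hilbert space, by §2.2.

The family is *full* if there is $\delta>0$ such that:

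- $\pm\delta$ is not an eigenvalue of any $\mathcal D_t$;
- there are module isometries $I_t$, continuous in $t$, from $K$ onto the spectral subspace of $\mathcal D_t$ for $(-\delta,\delta)$;
- the map $A:\Delta\to\mathcal S(K)$, $A(t)=I_t^{-1}\mathcal D_tI_t$, has no zero on $\partial\Delta$ and has nonzero Brouwer degree at $0$.

**Lemma 6.1.** *Let $f_t>0$ be smooth in $(t,x)$ and equal to $1$ outside a compact subset of $U$. After shrinking $\Delta$, the family $(f_t^2g(t),0)$ is full.*

*Proof.* By (3), its operators are unitarily equivalent to $f_t^{-1/2}D_{g(t)}f_t^{-1/2}$. At $t=0$ the kernel is $f_0^{1/2}K\cong K$. Choose $\delta>0$ so that $0$ is the only eigenvalue in $[-\delta,\delta]$, and choose a module isometry $I_0$ onto the kernel. For small $t$ the spectral projections $\Pi_t$ are smooth in $t$. Let $I_t$ be the isometric factor in the polar decomposition of $\Pi_tI_0$.

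Then $A(0)=0$. The derivative $dA(0)t$ corresponds to the quadratic form $f_0^{1/2}v\mapsto Q_{h_t}(v)$, since all other terms contain $D_{g_1}v=0$. So $dA(0)$ is invertible, and $A$ has degree $\pm1$ on a small ball. ∎

**Lemma 6.2.** *If $(G,0)$ is full, there are $t\in\Delta$ and $c>0$ with $m_{c^2G_t}=m$ on $[-L,L]$.*

*Proof.* Nonzero degree implies that $A(\Delta)$ contains a neighbourhood of $0$. Take $c<\delta/L$ small, and $t$ with $A(t)=cA_0$. The Dirac operator of $c^2G_t$ is $c^{-1}D_{G_t}$. Its spectral part in $(-\delta/c,\delta/c)$ is therefore isomorphic to $(K,A_0)$. ∎

Lemmas 6.1 and 6.2, with $f_t=1$, prove the existence assertion of **Theorem A**. Necessity is in Lemma 2.1. ∎

## 7. Proof of Theorem B

### 7.1. Fullness is stable under weak approximation

**Lemma 7.1.** *Let $(G,H)$ be full. Let $(G^j,H^j)$ be families with $G^j_t=(G_t)_{b^j_t}$, where $b^j_t$ is smooth in $t$. Using the identification by $b^j_t$, write their operators as $\mathcal D_t+V_{j,t}$, with*
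$$V_{j,t}=\sum_ie_i\cdot\nabla_{(b^j_t-1)e_i}+W_{j,t}.$$
*Suppose that $|b^j_t-1|\le1/(2\sqrt n)$ in operator norm, and that the endomorphisms $W_{j,t}$ are uniformly bounded. Suppose also that $b^j_t-1$ and $W_{j,t}$ tend weakly to zero, uniformly in $t$. Then $(G^j,H^j)$ is full for large $j$.*

*Proof.* We have $\|V_{j,t}\psi\|\le\frac12\|\nabla\psi\|+C\|\psi\|$. The Lichnerowicz formula then gives
$$\|\psi\|_{H^1}\le C(\|(\mathcal D_t+V_{j,t})\psi\|+\|\psi\|).$$
After complexification, the resolvents $(\mathcal D_t+V_{j,t}\pm i)^{-1}$ are thus uniformly bounded from $L^2$ to $H^1$. By duality they are uniformly bounded from $H^{-1}$ to $L^2$.

We claim that $\|V_{j,t}\|_{H^1\to H^{-1}}\to0$ uniformly in $t$. Take any sequence $t_j$, write $V_j=V_{j,t_j}$, and let $\psi_j,\varphi_j$ be bounded in $H^1$. Along a subsequence they converge in $L^2$ to $\psi,\varphi\in H^1$. Since $V_j$ is symmetric,
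$$\langle V_j\psi_j,\varphi_j\rangle=\langle V_j\psi_j,\varphi_j-\varphi\rangle+\langle\psi_j-\psi,V_j\varphi\rangle+\langle\psi,V_j\varphi\rangle.$$
The first two terms tend to zero by the uniform bound $H^1\to L^2$. The last tends to zero because the coefficients of $V_j$ are bounded and tend weakly to zero. This proves the claim.

The resolvent identity now gives norm resolvent convergence, uniformly in $t$. So the spectral projections $\Pi^j_t$ for $(-\delta,\delta)$, and the operators restricted to their ranges, converge uniformly in norm. Let $I^j_t$ be the isometric factor of $\Pi^j_tI_t$. Then $A^j\to A$ uniformly on $\Delta$, so the degrees agree for large $j$. ∎

From now on we suppress $t$. All constructions are smooth in $t$, and all estimates are uniform in $t$. We use the coordinates on $U$.

### 7.2. Replacing a change of metric by a potential

**Lemma 7.2.** *There is $\tau_0=\tau_0(n)>0$ with the following property. Let $(G,H)$ be full, let $\phi$ be a nonzero linear function on $U$, and let $\tau\in C_c^\infty(U)$ satisfy $|\tau|\le\tau_0$. Put*
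$$G'=\frac1{1+\tau^2}\Big(G+\tau^2\frac{d\phi^2}{|d\phi|_G^2}\Big).\tag{10}$$
*Then $(G',H')$ is full for some $H'$.*

*Proof.* We first construct loops of rotations of $\mathbb R^{n-1}$ whose averages are scalar. Let $J_{ik}$, $i<k$, generate the rotations of the coordinate planes. Let $\beta_{ik}$ be translates, with disjoint supports, of one nonzero odd smooth function $\beta$ on $\mathbb R/\mathbb Z$. Put
$$R_\theta(s)=\exp\Big(\theta\sum_{i<k}\beta_{ik}(s)J_{ik}\Big).$$
Each coordinate axis lies in $n-2$ coordinate planes, so
$$\int_0^1R_\theta(s)\,ds=c(\theta)\,{\rm id},\qquad c(\theta)=1-(n-2)\int_0^1\big(1-\cos(\theta\beta(s))\big)\,ds.$$
Since $n\ge3$, we have $c(\theta)^{-2}-1=\theta^2q(\theta)$ with $q$ smooth and $q(0)>0$. Inverting $\tau=\theta\sqrt{q(\theta)}$ gives a smooth function $\theta(\tau)$ near $0$, with $\theta(0)=0$ and $c(\theta(\tau))=(1+\tau^2)^{-1/2}$.

Choose a $G$-orthonormal frame of $\ker d\phi$ over $U$. Define $b^j$ to be the identity on $\operatorname{grad}\phi$, and
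$$b^j=(1+\tau^2)^{1/2}R_{\theta(\tau)}(j\phi)\quad\text{on }\ker d\phi .$$
It is the identity outside $\operatorname{supp}\tau$, and $G_{b^j}=G'$ for every $j$. For small $\tau_0$ we have $|b^j-1|\le1/(2\sqrt n)$. The loop has average equal to the identity, so $b^j\to1$ weakly.

The only unbounded part of $\nabla b^j$ has the form $j\,d\phi\otimes B_j$, where $B_j$ takes values in $\ker d\phi$. It contributes nothing to $\operatorname{div}b^j$. Thus $\operatorname{div}b^j$ is bounded. It tends weakly to zero because $b^j\to1$ weakly.

Let $H^j$ be the 3-form that corresponds to $H-\Theta(b^j)$ under the isometry $b^j$. By (1), the family $(G',H^j)$ satisfies Lemma 7.1 with $W_j=\frac12\operatorname{div}b^j$. ∎

**Proposition 7.3.** *There is a full family $(g_0,H)$, in which the metric is $g_0$ for every $t$.*

*Proof.* Choose $\eta\in C_c^\infty(U)$ equal to $1$ wherever some $g(t)$ differs from $g_0$. Choose $C>0$ such that $(1+C)g_0-g(t)$ is positive definite.

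We use Nash's decomposition [Na]. A smooth positive definite tensor on $\bar U$, depending smoothly on $t\in\Delta$, is a finite sum of terms $a_k^2d\phi_k^2$, with fixed nonzero linear functions $\phi_k$ and smooth coefficients $a_k$. This gives
$$(1+C\eta^2)g_0-g(t)=\eta^2\big((1+C)g_0-g(t)\big)=\sum_{k=1}^pa_k^2\,d\phi_k^2$$
with $a_k$ compactly supported in $U$. By splitting each term into many equal terms, we may assume $|a_k|\,|d\phi_k|_{g(t)}\le\tau_0$. Put
$$g^k=g(t)+\sum_{i\le k}a_i^2d\phi_i^2,\qquad \tau_k=a_k|d\phi_k|_{g^{k-1}} .$$
Since $g^{k-1}\ge g(t)$, we have $|\tau_k|\le\tau_0$. Define
$$f_p=(1+C\eta^2)^{-1/2},\qquad f_{k-1}=(1+\tau_k^2)^{1/2}f_k,\qquad G^k=f_k^2g^k .$$
Then $G^p=g_0$, and $G^k$ is obtained from $G^{k-1}$ by (10). The metric $G^0$ is conformal to $g(t)$, so $(G^0,0)$ is full by Lemma 6.1, after shrinking $\Delta$. Apply Lemma 7.2 successively $p$ times. ∎

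### 7.3. Replacing the potential by small oscillations

Let $(G,H)$ be full, and let
$$H_0=u\,dx^{i_1}\wedge dx^{i_2}\wedge dx^{i_3},\qquad u\in C_c^\infty(U).$$
Put $\phi=x^{i_1}$. Apply Gram–Schmidt to the gradients of these three coordinates to get orthonormal fields $e_1,e_2,e_3$. Choose $\eta\in C_c^\infty(U)$ equal to a positive constant on $\operatorname{supp}u$. Define $a\in C_c^\infty(U)$, supported in $\operatorname{supp}u$, by
$$H_0=\tfrac12a\eta\,|d\phi|\,e_1\wedge e_2\wedge e_3 .$$
Let $B_1,B_2$ be zero on the orthogonal complement of $\operatorname{span}(e_2,e_3)$, and on this plane let
$$B_1=\begin{pmatrix}a&0\\0&-a\end{pmatrix},\qquad B_2=\begin{pmatrix}0&\eta\\ \eta&0\end{pmatrix}.$$
Set
$$Z_j=j^{-1/2}(B_1\cos j\phi+B_2\sin j\phi),\qquad b^j=\exp Z_j .$$

**Lemma 7.4.** *For large $j$ the family $(G_{b^j},H-H_0)$ is full. The metrics $G_{b^j}$ have the same volume form as $G$ and converge uniformly to $G$. If $\frac12g_0\le G\le2g_0$, the Hölder seminorms satisfy*
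$$\limsup_{j\to\infty}\,[G_{b^j}-G]_{1/2}\le C\sup(|a|+|\eta|),\tag{11}$$
*where $C$ depends only on $g_0$ and the coordinates.*

*Proof.* Since $Z_j$ is trace free, $\det b^j=1$. As in Lemma 7.2, differentiating the oscillating phase contributes nothing to the divergence. So $\operatorname{div}b^j=O(j^{-1/2})$.

Each $\nabla_Xb^j$ is symmetric. Hence in the formula for $\Theta(b^j)$ we may replace $(b^j)^{-1}$ by $(b^j)^{-1}-1=-Z_j+O(j^{-1})$. Also
$$\nabla_{b^je_i}b^j=j^{1/2}d\phi(e_i)\,(B_2\cos j\phi-B_1\sin j\phi)+O(1).$$
The skew part of $(B_1\cos s+B_2\sin s)(B_2\cos s-B_1\sin s)$ is $\frac12[B_1,B_2]$, and $[B_1,B_2]e_2=-2a\eta e_3$. Therefore
$$\Theta(b^j)=-\frac18\sum_{i,k,l\ \rm distinct}d\phi(e_i)\langle[B_1,B_2]e_k,e_l\rangle e_ie_ke_l+O(j^{-1/2})=H_0+O(j^{-1/2}).$$
By (1), the family $(G_{b^j},H-H_0)$ satisfies Lemma 7.1, with $b^j\to1$ and $W_j\to0$ uniformly.

Finally, put $s_0=\sup(|a|+|\eta|)$ and $y_j=G_{b^j}-G$. For large $j$,
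$$\|y_j\|_\infty\le Cs_0j^{-1/2},\qquad \|\partial y_j\|_\infty\le Cs_0j^{1/2}+O(1).$$
Derivatives of $G$, $a$ and $\eta$ enter only the $O(1)$ term. The interpolation inequality $[y]_{1/2}\le C\|y\|_\infty^{1/2}\|\partial y\|_\infty^{1/2}$ gives (11). ∎

The seminorms of successive perturbations do not add up. If $y$ is smooth and $y_j\to0$ uniformly, then
$$\limsup_j\,[y+y_j]_{1/2}\le\max\Big\{[y]_{1/2},\ \limsup_j\,[y_j]_{1/2}\Big\}.\tag{12}$$
Indeed, at distances at least $d$ the Hölder quotients of $y_j$ tend to zero. At distances less than $d$ those of $y$ are at most $Cd^{1/2}$. Let $d\to0$.

**Proof of Theorem B.** Start with the full family $(g_0,H)$ of Proposition 7.3. For a large integer $R$, split each coordinate component of $H$ into $R$ equal parts. Remove these $R\binom n3$ parts one at a time by Lemma 7.4. At every step use $\eta=R^{-1/2}\eta_0$, where $\eta_0\in C_c^\infty(U)$ is a fixed cutoff equal to $1$ on $\operatorname{supp}H$.

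As long as the metrics lie between $\frac12g_0$ and $2g_0$, we have $|a|\le CR^{-1/2}$. The right side of (11) is then at most $C_1R^{-1/2}$, where $C_1$ is independent of $R$ and of the step. Fix $R$ with $C_1R^{-1/2}<\varepsilon/2$.

Choose the frequencies $j$ successively large. By uniform convergence and (12), we can arrange at every step that the family is full and that
$$\tfrac12g_0<G<2g_0,\qquad \|G-g_0\|_\infty<\varepsilon/2,\qquad [G-g_0]_{1/2}<\varepsilon/2 .$$
After the last step we have a full family $(G,0)$. Each of its metrics equals $g_0$ outside $U$, has volume form $dv_{g_0}$, and is within $\varepsilon$ of $g_0$ in $C^{0,1/2}$. Lemma 6.2 completes the proof. ∎

## 8. Proof of Theorem C

Write $g=(g_0)_b$ with $b$ positive symmetric. If $\varepsilon=\|g-g_0\|_{C^{0,\beta}}$ is small, then $\|b-1\|_{C^{0,\beta}}\le C\varepsilon$. We claim that
$$|\langle(D_g-D_{g_0})\psi,\psi\rangle|\le C\varepsilon\|\psi\|_{H^{1/2}}^2 .\tag{13}$$

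We estimate the terms of (1). The first-order term satisfies (13), because $\nabla:H^{1/2}\to H^{-1/2}$ is bounded and $C^{0,\beta}$ functions are multipliers of $H^{1/2}$ for $\beta>\frac12$. The divergence term is skew, so it contributes zero.

After a partition of unity, the contribution of $\Theta(b)$ is a finite sum of integrals
$$\int uw\quad\text{and}\quad\int(\partial u)\,w,\qquad w=f\psi_1\psi_2 .$$
Here $u$ is a localized entry of $b-1$, the compactly supported function $f$ is bounded in $C^{0,\beta}$, and $\psi_1,\psi_2$ are localized components of $\psi$. Integrals of the first kind clearly satisfy the bound.

For the second kind, normalize $\|\psi\|_{H^{1/2}}=1$. The inequality $\|\psi_i(\cdot+y)-\psi_i\|_{L^2}\le C|y|^{1/2}$ gives
$$\|w\|_{L^1}\le C,\qquad \|w(\cdot+y)-w\|_{L^1}\le C|y|^{1/2}.$$
The Littlewood–Paley pieces at frequency $2^k$ therefore satisfy
$$\|w_k\|_{L^1}\le C2^{-k/2},\qquad \|(\partial u)_k\|_{L^\infty}\le C\varepsilon2^{k(1-\beta)}.$$
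Only comparable frequencies pair nontrivially, so
$$\Big|\int(\partial u)w\Big|\le C\varepsilon\sum_{k\ge0}2^{k(1/2-\beta)}\le C\varepsilon .$$
This proves (13).

By polarization, $D_g-D_{g_0}$ has norm at most $C\varepsilon$ from $H^{1/2}$ to $H^{-1/2}$. The operator $D_{g_0}$ is Fredholm between these spaces. The kernel dimension of a Fredholm operator cannot increase under a sufficiently small perturbation, which proves the theorem. ∎
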